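\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\CC{\mathbb C}\def\RR{\mathbb R}\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\a{\mathfrak a}\def\Hen{\mathfrak H}
\def\Hc{\mathcal H}\def\Oc{\mathcal O}\def\Zc{\mathcal Z}\def\Sc{\mathcal S}
\def\Uo{U^\infty(\mathfrak g)}\def\Ad{\operatorname{Ad}}\def\eps{\varepsilon}\def\phi{\varphi}
\def\pf{\noindent{\sl Proof: }}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}

\begin{document}
\title{Automorphic forms and differential equations of infinite order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sato and his school characterized the Riemann Thetanullwert by a modular invariant system of local equations of infinite order, and Kapranov traced these equations to supersymmetry. Their construction is tied to the Weil representation. We prove that a local characterization exists for every automorphic form.

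Let $\Gamma$ be an irreducible lattice in a semisimple Lie group $G$, and let $\Uo$ be the algebra of invariant differential operators of infinite order on $G$. We show that an automorphic functional generates all hyperfunction vectors of its representation over $\Uo$. We deduce that the analytic vectors of the representation are exactly the local solutions of finitely many equations from $\Uo$, and that these equations generate a $\Gamma$-invariant closed ideal. In particular, every Siegel modular form is, up to a factor, the only local solution of such a system. The proof combines propagation of holomorphic extendability with Ratner's theorem.
\end{abstract}

\tableofcontents
\addtocounter{section}{-1}
\numberwithin{equation}{section}

\section{Introduction}

\paragraph{Sato's approach to modularity.}
Differential operators of infinite order, such as $\cos\sqrt{d/d\tau}$, are local: they act on germs. Sato \cite{Sa} observed that the Thetanullwert is determined by equations of this kind in the modular variable. Since the system is modular invariant, modularity of its solution becomes a consequence of a local uniqueness theorem. The idea was developed in \cite{SKK,KKT,Yo}. Kapranov \cite{Ka} identified the operators as exponentials of odd elements of $\mathfrak{osp}(1|2n)$ and established the characterization in every genus.

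All these systems come from Heisenberg relations between operators of order less than one. Kawai \cite{Kw2} remarked that the known examples were all related to theta values and posed the problem of finding others. Kapranov asks how general the phenomenon is. No Heisenberg relations are in sight for Ramanujan's $\Delta$, for a Maass form, or for a form on a compact quotient. The goal of this paper is to show that the local characterization holds nevertheless, for all automorphic forms.

The choice of coefficients matters, since any $f$ satisfies $du=(df/f)u$. We allow only the completed enveloping algebra $\Uo$, the even case of the algebra introduced in \cite[\S1.5]{Ka}. It depends neither on the form nor on the lattice.

\paragraph{The main points of the paper.}
Let $G$ be a connected semisimple Lie group with finite center and no compact factors, $K$ a maximal compact subgroup and $\Gamma$ an irreducible lattice. Let
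\[
\pi\subset C^\infty(\Gamma\backslash G)
\]
be a Harish-Chandra module, that is, an admissible $(\g,K)$-submodule of finite length. Every $K$-finite function which is finite under the center $\Zc(\g)$ of $U(\g)$ generates such a module. We assume no growth condition, unitarity or irreducibility.

Let $E$ be the space of analytic vectors of $\pi$, and $V=E'$ the space of hyperfunction vectors. Evaluation at the identity is a $\Gamma$-invariant vector $\ell\in V$, and $v\in E$ corresponds to the function $\phi_v(g)=\ell(gv)$ on $\Gamma\backslash G$. The algebra $\Uo$ acts on functions and on $V$ on the right, and we write this action with a slash.

\begin{thm}\label{generation}
We have $V=\ell\,|\,\Uo$. The map sending $v$ to the germ of $\phi_v$ at $e$ is a topological isomorphism of $E$ onto a closed subspace of the space of germs.
\end{thm}

\begin{thm}\label{system}
Let $I\subset\Uo$ be the annihilator of $\ell$. There are $P_1,\dots,P_q\in I$ with the following properties.

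(a) On any connected open subset of $G$, the real analytic solutions of
\[
u|P_1=\dots=u|P_q=0
\]
are exactly the restrictions of the $\phi_v$, $v\in E$. Thus every local solution extends to $G$ and is $\Gamma$-invariant.

(b) The closed right ideal generated by the $P_a$ is $I$, and it is $\Ad(\Gamma)$-invariant. If $\operatorname{End}(\pi)=\CC$, then $\Ad(g)I=I$ if and only if $\ell|g\in\CC\ell$.
\end{thm}

So invariance of the local equations is equivalent to automorphy up to a character, as in Sato's example. For holomorphic forms we obtain:

\begin{thm}\label{holomorphic}
(a) Let $G/K$ be Hermitian and let $f\ne0$ be a holomorphic automorphic form for $\Gamma$ of any irreducible, possibly vector-valued, weight. There are $P_1,\dots,P_q\in\Uo$, generating a $\Gamma$-invariant closed right ideal, such that the local holomorphic solutions of $u|P_1=\dots=u|P_q=0$ on $G/K$ are exactly the constant multiples of $f$.

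(b) Let $f_1,\dots,f_m$ be linearly independent Siegel modular forms of genus $n$, of any level, and of the same scalar weight $k\in\frac12\ZZ$, $k>\frac{n-1}2$. Let $h_1,\dots,h_m$ be arbitrary holomorphic functions on the Siegel half-space $\Hen_n$. There is one $P\in U^\infty(\mathfrak{sp}(2n))$ with $f_a|_kP=h_a$ for all $a$.
\end{thm}

For instance, every holomorphic function on the upper half-plane is $\Delta|_{12}P$ for some $P\in U^\infty(\mathfrak{sl}_2)$. Forms with a multiplier of finite order are covered by passing to its kernel.

\paragraph{Role of unipotent dynamics.}
Theorem \ref{generation} is a regularity statement: if $\phi_v$ extends to a complex ball around one point, then so does the vector-valued function $g\mapsto gv$. At a first singular point of the latter, the conormal is a nilpotent element $\xi$. Extendability propagates along the centralizer of $\xi$, and the lattice carries the given ball around $\Gamma\backslash G$. By Ratner's theorem these two motions reach enough points to remove the singularity.

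Once $\ell$ is known to be a generator, it can be thinned out to a generator with a lacunary Fourier series along a given circle in $G$. A lacunary series satisfies a local equation, and by Fabry's gap theorem that equation forces continuation around the circle. These equations replace Sato's exponentials.

\paragraph{Relation to earlier work.}
Ratner's theorem was applied to centralizers of nilpotent elements, in the microlocal study of automorphic forms, by Nelson and Venkatesh \cite{NV}. Estimates for the size of $\ell$ appear in \cite{BR,Re}, and \cite{KrS} compares automorphic sup norms by Ratner's theory. Generation of analytic vectors by convolutions with large support is studied in \cite{GKKS}; here the support is one point.

Our propagation argument adapts the Bony--Sj\"ostrand theorem on normal sets \cite[\S8.5]{Ho} and the propagation along complex curves of Hanges and Treves \cite{HT}. Operators of infinite order relating conical and Whittaker vectors are due to Goodman and Wallach \cite{GW}, see also \cite{Ma}; Section \ref{conical-section} uses a construction of the same kind in the opposite direction. For gap theorems from the point of view of infinite order equations, see \cite{Kw1}.

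\paragraph{Possible further directions.}
Two features of the theta case are not reproduced. First, our operators are not explicit, since they come from the Hahn--Banach theorem. Second, the system of \cite{Ka} is part of a finite Koszul complex which is $\RR$-holonomic. We prove that our system has trivial characteristic variety on $G/K$ (Proposition \ref{char}), but we do not construct a finite free resolution. We do not know whether $I$ is finitely generated without taking the closure.

\paragraph{Organization of the paper.}
Section \ref{basics} reduces generation to analytic continuation. Section \ref{conical-section} shows that the translates of $\ell$ by a compact set suffice to control a Hilbert norm. Theorem \ref{generation} is proved in Section \ref{continuation}, lacunary generators are constructed in Section \ref{lacunary}, and the other two theorems are proved in Section \ref{finite}. The appendix contains the dynamical input.

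\paragraph{Notations and conventions.}
We write $\langle\,,\rangle$ for the Killing form, $\g_\xi$ for the centralizer of $\xi$, and $J\subset\Zc(\g)$ for the annihilator of $\pi$, an ideal of finite codimension. Enveloping algebras are complex. The letters $M,c$ denote positive constants which may change from line to line. Irreducibility of $\Gamma$ means that $\Gamma G_1$ is dense in $G$ for every nontrivial connected normal subgroup $G_1$.

\numberwithin{equation}{subsection}

\section{Operators of infinite order and analytic vectors}\label{basics}

\subsection{The algebra $\Uo$}

Let $G_\CC$ be a complex group with Lie algebra $\g_\CC$. We identify a small neighborhood of $e$ in $G$ with its image in $G_\CC$. Let $B_r\subset G_\CC$ be the exponential of the ball of radius $r$ for an $\Ad(K)$-invariant Hermitian norm. The number $r$ is always small, and $\|u\|_r$ is the supremum on $B_r$.

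The space $\Oc_e$ of holomorphic germs at $e$ is a Silva space, that is, an inductive limit of a sequence of Banach spaces with compact transition maps. We put
\[
\Uo=\Oc_e',\qquad \|P\|_r=\sup\{|P(u)|:\ u\in\Oc(B_r),\ \|u\|_r\le1\}.
\]
This is a Fr\'echet algebra under convolution, and it contains $U(\g)$. For a function $u$ put
\[
(u|g)(z)=u(gz),\qquad (u|P)(z)=P\bigl(y\mapsto u(yz)\bigr).
\]
The operator $u\mapsto u|P$ is an endomorphism of the sheaf of holomorphic functions on $G_\CC$ and of the sheaf of real analytic functions on $G$. It commutes with right translations.

The Cauchy inequality for $u(e^{t_1Y_1}\cdots e^{t_kY_k})$ gives
\begin{equation}\label{words}
\|Y_1\cdots Y_k\|_r\le (Mk/r)^k
\end{equation}
for $Y_a$ in a fixed bounded subset of $\g_\CC$. Hence $\Theta(Y)\in\Uo$ for every entire function $\Theta$ of minimal exponential type.

\subsection{A criterion for generation}

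\paragraph{Analytic vectors.}
Let $\Hc$ be a Hilbert globalization of $\pi$ on which $K$ acts unitarily. Let $\Hc_r$ be the Banach space of vectors whose orbit map $y\mapsto yv$ extends to a bounded holomorphic map $B_r\to\Hc$, with the supremum norm $\|v\|_r$. The group $K$ acts on it isometrically. The space of analytic vectors is $\varinjlim\Hc_r$.

\begin{thm}[Schmid \cite{Sc,KS}; see also \cite{GKS}]\label{schmid}
The topological $G$-module $E$ of analytic vectors is the same for all Banach globalizations of $\pi$. The map sending $\psi$ to the matrix coefficients $\phi_{\psi,v}(g)=\psi(gv)$ identifies $V=E'$ with $\operatorname{Hom}_{\g,K}(\pi,C^\infty(G))$.
\end{thm}

The inclusion $\Hc_{2r}\to\Hc_r$ is compact. Indeed, the unit ball of $\Hc_{2r}$ is $K$-equicontinuous in $\Hc_r$. So it is uniformly approximated by its convolutions with $K$-finite functions, and these lie in finite-dimensional spaces. Thus $E$ is a Silva space.

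The algebra $\Uo$ acts on $E$. We put $(\psi|g)(v)=\psi(gv)$ and $(\psi|P)(v)=\psi(Pv)$, so that $\phi_{\psi|P,v}=\phi_{\psi,v}|P$. We call $\psi\in V$ a {\em generator} if $\psi|\Uo=V$, and {\em faithful} if $\phi_{\psi,v}\ne0$ for all $v\neq0$. It suffices to test the latter on $v\in\pi$, so $\ell$ is faithful.

\begin{prop}\label{criterion}
Let $\psi$ be faithful. Suppose that whenever $v\in E$ and $\phi_{\psi,v}$ extends holomorphically to $B_r$, the orbit map of $v$ also extends to $B_r$. Then $\psi$ is a generator, the map $j:v\mapsto\phi_{\psi,v}$ is a closed embedding $E\to\Oc_e$, and
\begin{equation}\label{observe}
\|v\|_{r/2}\le M(r)\,\|\phi_{\psi,v}\|_r
\end{equation}
whenever $\phi_{\psi,v}$ extends to a bounded holomorphic function on $B_r$.
\end{prop}

\pf The space of such $v$ lies in $\Hc_{r/2}$. It is complete for each of the norms $\|v\|_{r/2}+\|jv\|_r$ and $\|v\|_{r/4}+\|jv\|_r$, so they are equivalent. As $\Hc_{r/2}\to\Hc_{r/4}$ is compact and $j$ is injective, \eqref{observe} follows by the usual compactness argument.

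Hence $j(E)$ meets each Banach step of $\Oc_e$ in a closed subspace. In a Silva space this implies that $j(E)$ is closed, and $j$ is an isomorphism onto it by the open mapping theorem. By Hahn--Banach, every element of $V$ has the form $v\mapsto P(jv)=(\psi|P)(v)$. \qed

\section{Conical vectors from an automorphic vector}\label{conical-section}

\subsection{Statement}

Let $C\subset G$ be compact. We say that $\beta\in V$ is {\em $C$-dominated} if
\[
\beta=\sum_\nu\Bigl(\int_C\ell|x\;dm_\nu(x)\Bigr)\Big|\,Q_\nu,\qquad
\sum_\nu\|m_\nu\|\,\|Q_\nu\|_r<\infty\ \text{ for all }r,
\]
where the $m_\nu$ are complex measures on $C$ and $Q_\nu\in U(\g)$. Such vectors form a $U(\g)$-submodule of $V$.

\begin{prop}\label{conical}
There are an Iwasawa decomposition $G=ANK$, a compact set $C$, and a finite-dimensional $AN$-stable space $\sigma\subset V$ of $C$-dominated vectors, such that no nonzero $v\in\pi$ satisfies $\beta(gv)=0$ for all $\beta\in\sigma$, $g\in G$.
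\end{prop}

Given this, $v\mapsto\bigl(g\mapsto(\beta\mapsto\beta(gv))\bigr)$ embeds $\pi$ into $\operatorname{Ind}_{AN}^G\sigma^*=L^2(K,\sigma^*)$. In later sections $\Hc$ is the closure of the image.

\subsection{Proof of Proposition \ref{conical}}

\paragraph{A bounded orbit of $N$.}
We can choose the minimal parabolic subgroup so that $N\subset\Gamma C$ for some compact $C$. This is trivial for cocompact $\Gamma$. In real rank one, take a cuspidal parabolic \cite{GR}. In higher rank $\Gamma$ is arithmetic \cite{Mar}, and we take a minimal real parabolic inside a minimal $\QQ$-parabolic $\mathbf Q$. Then $N$ lies in the subgroup of $\mathbf Q(\RR)$ on which all rational characters have modulus one, and the integral points are cocompact in that subgroup \cite{Bo}.

Fix $h\in\a$ and a basis $Y_1,\dots,Y_s$ of $\n$ with $[h,Y_a]=d_aY_a$, where the $d_a$ are positive integers. For a word $\alpha=(\alpha_1,\dots,\alpha_k)$ put $|\alpha|=k$, $Y_\alpha=Y_{\alpha_1}\cdots Y_{\alpha_k}$ and $d_\alpha=\sum d_{\alpha_a}$.

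\paragraph{Entire smoothing.}
Let $x_a$ be the exponential coordinates on $N$, given the weights $d_a$, and let $L$ be a common multiple of the weights. Put $q(x)=\sum x_a^{2L/d_a}$. For $y\in N_\CC$, the polynomial $q(xy^{-1})-q(x)$ has weight less than $2L$ in $x$. So for $\kappa=e^{-q/\delta}$, $\delta>0$, the map $y\mapsto\kappa(\cdot\,y^{-1})$ is entire from $N_\CC$ to $L^1(N)$. Put
\[
\ell_\kappa=\int_N\kappa(x)\,\ell|x\;dx .
\]
The integral converges because $\ell|N\subset\ell|C$. After normalization, $\ell_\kappa\to\ell$ as $\delta\to0$. By the Cauchy inequality on polydiscs of radius $1/(\eps k)$, there are measures $m_\alpha$ on $C$ with
\begin{equation}\label{entire}
\ell_\kappa|Y_\alpha=\int_C\ell|x\;dm_\alpha(x),\qquad \|m_\alpha\|\le M_\eps(\eps k)^k,\quad k=|\alpha|,
\end{equation}
for every $\eps>0$.

\paragraph{An equation for $h$.}
There are a monic polynomial $b$, of some degree $m$, and $u_a\in U(\g)$ of order at most $m-1$, such that
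\begin{equation}\label{HC}
b(h)\equiv\sum_aY_au_a\pmod{JU(\g)}.
\end{equation}
To see this, let $\gamma_0$ be the Harish-Chandra homomorphism from $\Zc(\g)$ to the center of the enveloping algebra of the centralizer of $\a$. It does not raise orders, and $D-\gamma_0(D)\in\n U(\g)$. The polynomial whose roots are the Weyl conjugates of $h$ gives a relation $h^p+\sum_a\gamma_0(D_a)h^{p-a}=0$ with $D_a\in\Zc(\g)$ of order at most $a$. For a character $\chi$ of $\Zc(\g)$ we get
\[
b_\chi(h):=h^p+\sum_a\chi(D_a)h^{p-a}=\sum_a\gamma_0\bigl(\chi(D_a)-D_a\bigr)h^{p-a}.
\]
Choose finitely many characters, with repetitions, the product of whose kernels lies in $J$, and let $b=\prod b_\chi$. Then $b(h)$ is a sum of terms $\gamma_0(D)h^{p'}$ with $D\in J$ and $\operatorname{ord}D+p'\le m$. This gives \eqref{HC}.

\paragraph{Solving the equation.}
For real $t$ put $\psi_\alpha(t)=\ell_\kappa|Y_\alpha e^{th}$. By \eqref{HC},
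\[
b(\partial_t)\psi_\alpha(t)=\sum_ae^{d_at}\,\psi_{\alpha a}(t)|u_a .
\]
Let $\eta_0,\dots,\eta_{m-1}$ solve $b(\partial_t)\eta=0$ with $\eta_j^{(k)}(0)=\delta_{jk}$ for $k<m$. Put
\[
(R_a\eta)(t)=\int_0^t\eta_{m-1}(t-t')e^{d_at'}\eta(t')\,dt',\qquad R_\alpha=R_{\alpha_1}\cdots R_{\alpha_k}.
\]
Variation of constants gives $\psi_\alpha=\sum_j\eta_j\,\ell_\kappa|Y_\alpha h^j+\sum_a(R_a\psi_{\alpha a})|u_a$. Iterating,
\begin{equation}\label{picard}
\psi_\emptyset(t)=\sum_{\alpha,j}(R_\alpha\eta_j)(t)\;(\ell_\kappa|Y_\alpha)\,\big|\,h^ju_{\alpha_k}\cdots u_{\alpha_1}.
\end{equation}
To justify this, note that on a disc $|t|\le T$ in $\CC$ we have $|R_\alpha\eta_j|\le M^{k+1}/(mk)!$. By \eqref{words}, $\|h^ju_{\alpha_k}\cdots u_{\alpha_1}\|_r\le M^{k+1}k^{(m-1)k}$, with $M$ depending on $r$. In view of \eqref{entire}, the words of length $k$ contribute $O((M\eps)^k)$, where $M$ does not depend on $\eps$. The same bound shows that the remainder of the iteration tends to zero. So \eqref{picard} holds, extends $\psi_\emptyset$ to an entire function, and exhibits its values as $C$-dominated vectors. The same applies to every $\psi_\alpha$.

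\paragraph{The expansion at $t=-\infty$.}
Let $\Lambda$ be the set of roots of $b$. The Laplace transform of $R_\alpha\eta_j$ is a rational function with denominator $\prod_{l=0}^kb(\lambda-d_{\alpha_1}-\dots-d_{\alpha_l})$. The shifts are distinct, so its poles have order at most $m$. Hence $R_\alpha\eta_j$ is a combination of the functions $t^pe^{\mu t}$ with $p<m$ and $\mu\in\Lambda+\ZZ_{\ge0}$.

Let $\tau$ be the shift by $2\pi i$. Consider the entire functions killed by $\prod_\lambda(\tau-e^{2\pi i\lambda})^m$, where $\lambda$ runs over representatives of $\Lambda$ modulo $\ZZ$. Each is uniquely a sum of terms $t^pe^{\lambda t}H_{\lambda,p}(e^t)$ with $p<m$ and $H_{\lambda,p}$ holomorphic on $\CC^*$. The Laurent coefficients of the $H_{\lambda,p}$ are continuous for uniform convergence on compact sets. Applying them termwise to \eqref{picard}, we get
\[
\psi_\alpha(t)=\sum_{\mu\in\Lambda+\ZZ_{\ge0}}\ \sum_{p<m}t^pe^{\mu t}\beta_{\alpha,\mu,p},
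\]
where the $\beta_{\alpha,\mu,p}$ are $C$-dominated.

Since $\psi_\emptyset(t)|Y_\alpha=e^{d_\alpha t}\psi_\alpha(t)$, the vector $\beta=\beta_{\emptyset,\mu,p}$ satisfies $\beta|Y_\alpha=\beta_{\alpha,\mu-d_\alpha,p}$. This vanishes for long words, so $\beta$ annihilates $\n^k\pi$ for some $k$. The space $\pi/\n^k\pi$ is finite-dimensional \cite{CO}. So $\beta|U(\a+\n)$ is finite-dimensional, and hence $AN$-stable.

Suppose that all these $\beta$, for all $\kappa$, vanish on $Gv$. Then so do all $\ell_\kappa$, and hence $\ell$, so $v=0$. As $\pi$ has finite length, finitely many $\beta$ already have this property on $\pi$. We let $\sigma$ be the $U(\a+\n)$-module which they generate. \qed

\section{Analytic continuation of orbit maps}\label{continuation}

\subsection{The domain of continuation}\label{domain}

Let $\psi\in V$ be faithful, let $v\in E$, and suppose that $\phi=\phi_{\psi,v}$ extends holomorphically to $B_r$. Let $\Omega$ be the set of $z\in B_r$ such that the germ at $e$ of $y\mapsto\phi(yz)$ equals $\phi_{\psi,w}$ for some $w\in E$. This $w$ is unique, and we denote it by $F(z)$. Put $S=B_r\setminus\Omega$.

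If $z\in\Omega$, then $yz\in\Omega$ and $F(yz)=yF(z)$ for $y\in G_\CC$ near $e$. So $\Omega$ is open, $F:\Omega\to E$ is holomorphic, and $F$ is the orbit map of $v$ near $e$. Moreover,
\[
(\psi'\circ F)|P=(\psi'|P)\circ F,\qquad \psi'\in V,\ P\in\Uo .
\]
For real $Y\in\g$, a path $e^{tY}z$ in $B_r$ lies entirely in $\Omega$ or entirely in $S$. Indeed, for $z\in\Omega$ the identity $\phi(ye^{tY}z)=\psi(ye^{tY}F(z))$, with $y\in G$ near $e$, continues analytically in $t$.

To apply Proposition \ref{criterion} we must prove that $S$ is empty. A {\em contact} is a pair $(z_0,f)$, where $z_0\in S$ and $f$ is a real smooth function near $z_0$ with $f(z_0)=0$, $df(z_0)\ne0$ and $f\le0$ on $S$. If $S\ne\emptyset$, contacts exist: inflate a ball in $\Omega$ until it touches $S$. A {\em tangent ball} is a small ball in $\{f>0\}$, in exponential coordinates, with $z_0$ on its boundary. We say that a function on $\Omega$ {\em extends across} $z_0$ if its restriction to a tangent ball extends holomorphically to a neighborhood of $z_0$. This does not depend on the ball.

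\begin{lem}\label{noext}
As an $\Hc$-valued function, $F$ does not extend across $z_0$.
\end{lem}

\pf By the identity theorem, an extension would satisfy $F(yz)=yF(z)$ for $z$ near $z_0$ and $y\in G$ near $e$. So it would be a holomorphic map into some $\Hc_s$. The identity $\psi(yF(z))=\phi(yz)$ would then persist at $z_0$, giving $z_0\in\Omega$. \qed

\subsection{Normals}

For a real function $f$ define $\mu_f(z)\in\g$ by $\langle\mu_f(z),Y\rangle=\frac d{dt}f(e^{itY}z)|_{t=0}$, $Y\in\g$. The {\em normal} of a contact is $\xi=\mu_f(z_0)$. As $S$ is invariant under small real translations, $df(z_0)$ vanishes on the real directions. Hence $\xi\ne0$.

\begin{lem}\label{nilpotent}
Every normal is nilpotent.
\end{lem}

\pf Otherwise some homogeneous invariant polynomial of positive degree is nonzero at $\xi$. Take $D\in\Zc(\g)$ with this symbol, and a monic polynomial $D'$ in $D$ lying in $J$. Then $F|D'=0$, and $\{f=0\}$ is non-characteristic for $D'$ at $z_0$. By Zerner's theorem \cite[Th.~9.4.7]{Ho}, holomorphic solutions extend across non-characteristic real hypersurfaces. Its proof, by the Cauchy--Kowalewska theorem, applies to functions with values in $\Hc$. This contradicts Lemma \ref{noext}. \qed

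\medskip
For the rest of this section we fix a contact $(z_0,f)$ whose normal $\xi$ has an adjoint orbit $\mathcal N$ of the largest dimension among all normals. There are finitely many nilpotent orbits, and an orbit in the boundary of another has smaller dimension. So all normals close to $\xi$ lie in $\mathcal N$.

\begin{lem}\label{ruled}
For $X\in\g_\xi$ there are $\delta>0$ and a tangent ball $O$ such that $e^{itX}O\subset\Omega$ for $|t|<\delta$.
\end{lem}

\pf We follow the proof of \cite[Th.~8.5.9]{Ho}. Since $T_\xi\mathcal N=\g_\xi^\perp$, there is a smooth function $p$ on $\g$ which vanishes on $\mathcal N$ near $\xi$ and has $dp(\xi)=\langle X,\cdot\rangle$. Solve, for small $t$ and $z$ near $z_0$, the Hamilton--Jacobi equation
\[
\partial_tf_t+p(\mu_{f_t})=0,\qquad f_0=f-|z-z_0|^2 .
\]
Let $m(t)$ be the maximum of $f_t$ on the intersection of $S$ with a small closed ball around $z_0$. For $t=0$ it equals $0$ and is attained only at $z_0$. So for small $t$ each maximum point $z_t$ is close to $z_0$, and $(z_t,f_t-m(t))$ is a contact with normal close to $\xi$. Hence $\partial_tf_t(z_t)=0$. The function $m$ is Lipschitz and $m'(t)=\partial_tf_t(z_t)$ wherever it is differentiable, so $m\equiv0$. Thus $\{f_t>0\}\subset\Omega$ near $z_0$.

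Now follow the characteristic through $z_0$. Where $\mu=\xi$, the Hamiltonian vector field of $p(\mu)$ is the cotangent lift of the flow $z\mapsto e^{itX}z$. This lift keeps $\mu$ equal to $\xi$, because $[X,\xi]=0$. So it gives the characteristic. Along it, $f_t$ has derivative $-p(\xi)+\langle\xi,X\rangle$, which is zero since $\xi\in[\g,\xi]$.

Therefore the functions $z\mapsto f_t(e^{itX}z)$ vanish at $z_0$ and all have the differential $df(z_0)$ there. Their second derivatives are uniformly bounded, so they are positive on a common tangent ball. \qed

\subsection{Propagation}

Let $W\subset V$ be the space of $\psi'$ such that the scalar function $\psi'\circ F$ extends across $z_0$.

\begin{prop}\label{propagation}
We have $W|e^X\subset W$ for every $X\in\g_\xi$.
\end{prop}

\pf Let $\psi'\in W$, and take $\delta,O$ from Lemma \ref{ruled}. On $\Sigma\times O$, where $\Sigma=\{|\operatorname{Im}\zeta|<\delta\}$, put
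\[
H(s+it,z)=\psi'\bigl(e^{sX}F(e^{itX}z)\bigr).
\]
This function is holomorphic, since $F(yz)=yF(z)$ for small $y$. As $\psi'\in W$, it extends to the product of a neighborhood of a small closed disc $\Sigma_0$ around $0$ and a ball of some radius $2\rho$ around $z_0$.

Let $z_\eps\in O$ lie on the inner normal at distance $\eps$ from $z_0$. Expand $H(\zeta,z_\eps+w)=\sum_kH_k(\zeta,w)$ in homogeneous polynomials of $w$. For $|w|\le1$ we have $|H_k|\le M\rho^{-k}$ on $\Sigma_0$, and $|H_k|\le M_\eps(\eps/2)^{-k}$ on a fixed domain $\Sigma_1\Subset\Sigma$ containing $\Sigma_0$ and $1$. By the two constants theorem,
\[
|H_k(1,w)|\le M_\eps\bigl((\eps/2)^{1-\theta}\rho^\theta\bigr)^{-k},
\]
with $\theta>0$ independent of $k$ and $\eps$. For small $\eps$ we have $(\eps/2)^{1-\theta}\rho^\theta>\eps$. So the series of $H(1,\cdot)=(\psi'|e^X)\circ F$ converges in a ball containing $z_0$. \qed

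\begin{lem}\label{uniform}
(a) Let $C$ be compact and $\psi'|x\in W$ for all $x\in C$. Then the functions $(\psi'|x)\circ F$ extend to a common neighborhood of $z_0$, continuously in $x$.

(b) If $\ell|xg\in W$ for all $x\in C$, then $\beta|g\in W$ for every $C$-dominated $\beta$.
\end{lem}

\pf If $\Phi$ extends $(\psi'|x)\circ F$, then $z\mapsto\Phi(yz)$ extends $(\psi'|xy)\circ F$ for all $y\in G$ near $e$. Compactness gives (a). For (b), write $\beta|g=\sum_\nu(\int\ell|xg\,dm_\nu)|\Ad(g^{-1})Q_\nu$. By (a), the corresponding series of extensions converges uniformly near $z_0$. \qed

\subsection{Proof of Theorem \ref{generation}}

Take $\psi=\ell$ and suppose that $S\ne\emptyset$. Complete $\xi$ to an $\mathfrak{sl}_2$-triple with semisimple element $h_\xi$, and let $\g=\bigoplus\g_j$ be the grading by $\operatorname{ad}h_\xi$. Let $\mathbf P_\xi$ be the parabolic subgroup with Lie algebra $\bigoplus_{j\ge0}\g_j$, and put
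\[
U=\exp\Bigl(\g_\xi\cap\bigoplus\nolimits_{j>0}\g_j\Bigr).
\]
The following is proved in the appendix.

\begin{prop}\label{dynamics}
Let $h'\in\Ad(\mathbf P_\xi)h_\xi$, let $B\subset G$ be open and nonempty, and let $C\subset G$ be compact. Then $Ce^{-th'}\subset\Gamma BU$ for all large $t$.
\end{prop}

For $y$ in a small neighborhood $B$ of $e$ in $G$, the function $(\ell|y)(F(z))=\phi(yz)$ is holomorphic near $z_0$. So $\ell|B\subset W$. By $\Gamma$-invariance of $\ell$ and Proposition \ref{propagation},
\[
\ell|x\in W\quad\text{for all }x\in\Gamma BU.
\]

Take $A,N,C,\sigma$ from Proposition \ref{conical}, and let $k\in K$. By the Bruhat decomposition, $\mathbf P_\xi$ and the minimal parabolic containing $k^{-1}ANk$ have a common maximal split torus. Some $\mathbf P_\xi$-conjugate $h'$ of $h_\xi$ lies in its Lie algebra, and then $\Ad(k)h'\in\a+\n$. Thus $ke^{-th'}=p_tk$ with $p_t\in AN$.

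By Proposition \ref{dynamics}, applied to $Ck$, we have $Cp_tk\subset\Gamma BU$ for large $t$. By Lemma \ref{uniform}(b), $\sigma|p_tk\subset W$. Since $\sigma$ is $AN$-stable, we conclude that $\sigma|k\subset W$ for every $k\in K$.

By Lemma \ref{uniform}(a), $F$ now extends across $z_0$ as a function with values in $L^2(K,\sigma^*)$. By the identity theorem its values lie in the closed subspace $\Hc$. This contradicts Lemma \ref{noext}. So $S=\emptyset$, and Proposition \ref{criterion} gives the theorem. \qed

\section{Lacunary generators}\label{lacunary}

\subsection{Statement}

Call $X\in\operatorname{Lie}(K)$ {\em periodic} if $e^{2\pi X}=e$ in $G$ and $X$ has a nonzero component in each simple factor of $\g$. Let $\Pi_n$ be the projection onto the eigenspace $X=in$. Put $\ell_n=\ell\circ\Pi_n$, and $\ell_Z=\sum_{n\in Z}\ell_n\in V$ for $Z\subset\ZZ$.

\begin{thm}\label{gap}
For every periodic $X$ there is a set $Z=-Z$ of density zero, containing $0$, such that $\ell_Z$ is a generator.
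\end{thm}

For any such set $Z$ put
\[
\Theta(x)=x\prod_{n\in Z,\ n>0}\Bigl(1-\frac{x^2}{n^2}\Bigr),\qquad
\Theta_n(x)=\frac{\Theta(x)}{(x-n)\Theta'(n)},\quad n\in Z.
\]
The function $\Theta$ has minimal type, and $\ell_Z|\Theta(-iX)=0$, while $\ell_Z|\Theta_n(-iX)=\ell_n$.

We recall the classical bound $|\Theta'(n)|\ge e^{-o(|n|)}$. For $n>0$ we have $|\Theta'(n)|=2\prod_{m\ne n}|1-n^2/m^2|$. The factors with $m\ge2n$ contribute $e^{-o(n)}$. The remaining $q=o(n)$ factors contribute at least $(\lfloor q/2\rfloor!)^2/(2n)^q=e^{-o(n)}$. With \eqref{words} this gives
\begin{equation}\label{interp}
\|\Theta_n(-iX)\|_\rho\le M_{\rho,\eps}\,e^{\eps|n|}\qquad\text{for all }\rho,\eps>0 .
\end{equation}

\subsection{Proof of Theorem \ref{gap}}

\paragraph{Choice of $Z$.}
Let $M(\rho)$ be the constant in \eqref{observe} for $\ell$. Choose $\rho(n)\downarrow0$ so slowly that $\log M(\rho(n))\le o(n)$. Choose $\delta(n)\downarrow0$ so slowly that $\delta(n)\log(1/\rho(n))\to\infty$ and $n\delta(n)\to\infty$. Put $n_1=1$ and
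\[
n_{j+1}=n_j+\bigl\lceil n_j\sqrt{\delta_j}\,\bigr\rceil,\qquad \delta_j=\delta(n_j),\quad\rho_j=\rho(n_j).
\]
Let $Z$ consist of all $n$ with $\bigl||n|-n_j\bigr|\le2\delta_jn_j$ for some $j$, together with all $n$ with $|n|\le\nu$. This set has density zero.

We choose $\nu$ so that $\ell_Z$ is faithful. This is possible: the submodules $\{v\in\pi:\ell_n(Gv)=0\text{ for }|n|\le\nu\}$ decrease to zero, and $\pi$ has finite length.

\paragraph{Fourier components at a contact.}
Apply \S\ref{domain} to $\psi=\ell_Z$, and suppose that there is a contact $(z_0,f)$, with normal $\xi$. The conjugates of $X$ span $\g$. So after a small real translation we may assume that $\langle\xi,X\rangle\ne0$. Since $Z=-Z$, we may assume that $\langle\xi,X\rangle>0$.

Put $F_n=\Pi_nF$ and $\phi_n=\ell\circ F_n$. We have $F_n(e^{\zeta X}z)=e^{in\zeta}F_n(z)$ for small $\zeta$. Near $z_0$ the function $f$ increases along the flow $e^{itX}$. So, for a fixed small $t>0$, the formula
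\[
F_n(z)=e^{nt}\,\Pi_nF(e^{itX}z)
\]
extends every $F_n$ to a ball $D$ around $z_0$, with values in a fixed $\Hc_s$. On $D$ we have
\begin{equation}\label{crude}
\|F_n\|\le Me^{nt},\qquad|\phi_n|\le Me^{nt}\qquad(n\in\ZZ).
\end{equation}
We shall prove that $\|F_n\|\le Me^{-cn}$ near $z_0$ for all $n>0$. Then $\sum F_n$ extends $F$ across $z_0$, contradicting Lemma \ref{noext}, and the theorem follows from Proposition \ref{criterion}. Below, $D$ is shrunk finitely many times, independently of $n$. Let $c_0\ge1$ bound the moduli of the eigenvalues of $\operatorname{ad}X$.

\paragraph{Step 1: decay of $\phi_n$ on $Z$.}
For $n\in Z$ we have $\phi_n=\phi|\Theta_n(-iX)$, and $\phi$ is holomorphic near $z_0$. By \eqref{interp}, $|\phi_n|\le M_\eps e^{\eps|n|}$ on $D$. Since $\phi_n(z)=e^{-nt'}\phi_n(e^{-it'X}z)$ for small $t'>0$, we get, after shrinking $D$,
\begin{equation}\label{step1}
|\phi_n|\le Me^{-cn}\quad\text{on }D,\qquad n\in Z,\ n>0.
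\end{equation}

\paragraph{Step 2: decay of $F_n$ near the points $n_j$.}
Let $|n-n_j|\le c_0$ with $j$ large, and put $w=F_n(z)$. For $y$ near $e$ we have $\phi_{\ell,w}(y)=\sum_mA_m(y)$, where
\[
A_m(y)=\ell_m(yw)=\frac1{2\pi}\int_0^{2\pi}e^{i(m-n)\theta}\,\phi_m\bigl(e^{-\theta X}ye^{\theta X}z\bigr)\,d\theta .
\]
This is clear for $z$ in a tangent ball, and holds near $z_0$ by continuation. For $z$ in a smaller ball than $D$, the right side is holomorphic on a fixed $B_{\rho_0}$ and bounded by $\sup_D|\phi_m|$. It has weight $m-n$ under conjugation by $e^{\theta X}$, so it vanishes at $e$ to order at least $|m-n|/c_0$. By the Schwarz lemma,
\[
\|A_m\|_{\rho_j}\le(\rho_j/\rho_0)^{|m-n|/c_0}\sup\nolimits_D|\phi_m| .
\]
If $|m-n|\le\delta_jn_j$, then $m\in Z$ and \eqref{step1} applies. By \eqref{crude} and the condition $\delta_j\log(1/\rho_j)\to\infty$, the remaining terms have sum $O(e^{-n_j})$. So $\|\phi_{\ell,w}\|_{\rho_j}\le Me^{-cn_j}$. Now \eqref{observe} and the bound $M(\rho_j)\le e^{o(n_j)}$ give
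\begin{equation}\label{step2}
\|F_n\|\le Me^{-cn_j}\quad\text{on }D,\qquad|n-n_j|\le c_0 .
\end{equation}

\paragraph{Step 3: decay between the points $n_j$.}
Put $F^j=\sum_{n_j\le n<n_{j+1}}F_n$, and write $\approx$ for equality up to $O(e^{-cn_j})$ in $\Hc$, uniformly near $z_0$.

If $[X,Y]=idY$, then $YF_n=F_{n+d}|Y$. So $YF^j-F^j|Y$ is a sum of boundedly many terms $\pm F_n|Y$, with $n$ within $c_0$ of $n_j$ or $n_{j+1}$. By \eqref{step2} and the Cauchy inequality, $YF^j\approx F^j|Y$ for all $Y\in\g_\CC$. Integrating $\frac d{ds}\,e^{-sY}F^j(e^{sY}z)$, we get
\begin{equation}\label{almost}
F^j(yz)\approx yF^j(z)\qquad\text{for }y\in G\text{ near }e .
\end{equation}
Both sides are holomorphic in $z$. Differentiating in $z$ along $\Ad(y^{-1})X$ gives
\[
y^{-1}XF^j(yz)\approx\bigl(F^j|\Ad(y^{-1})X\bigr)(z).
\]

The adjoint representation has no trivial summand. So there are finitely many $y_a\in G$ near $e$ and real $\lambda_a$ with $\sum\lambda_a=1$ and $\sum\lambda_a\Ad(y_a^{-1})X=0$. Hence
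\[
\sum_a\lambda_a\,y_a^{-1}XF^j(y_az)\approx0 .
\]
On the other hand, $\|XF^j-in_jF^j\|\le(n_{j+1}-n_j)\|F^j\|=o(n_j)\|F^j\|$. Together with \eqref{almost} this gives
\[
n_j\|F^j(z)\|\le o(n_j)\|F^j(z)\|+O(n_je^{-cn_j}).
\]
So $F^j\approx0$. The projections $\Pi_n$ are orthogonal and $n_{j+1}/n_j\to1$, so $\|F_n\|\le Me^{-cn}$ for all $n>0$. This proves Theorem \ref{gap}. \qed

\section{The finite system}\label{finite}

\subsection{Proof of Theorem \ref{system}}

\paragraph{The equations.}
Choose finitely many conjugates $X_a$ of periodic elements which span $\g$ and whose loops $e^{tX_a}$, $0\le t\le2\pi$, generate $\pi_1(G)$. This is possible because the periodic elements of a maximal torus of $K$ generate its cocharacter lattice, which surjects onto $\pi_1(G)$.

A $G$-translate of a generator is a generator. So Theorem \ref{gap} gives generators $\psi_a$ and functions $\Theta^a$ with $\psi_a|\Theta^a(-iX_a)=0$. By Theorem \ref{generation} we can write $\psi_a=\ell|T_a$ and $\ell=\psi_a|Q_a$, with $T_a,Q_a\in\Uo$. Then $I$ contains the elements
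\begin{equation}\label{equations}
T_a\,\Theta^a(-iX_a),\qquad 1-T_aQ_a,\qquad\text{and a finite set of generators of }J.
\end{equation}
Let $\Sc$ be the sheaf of real analytic solutions on $G$ of a finite subset of $I$ containing \eqref{equations}. It is invariant under right translations.

\begin{prop}\label{constant}
The sheaf $\Sc$ is constant.
\end{prop}

\pf Let $u$ be a germ of $\Sc$ at $e$. Fix $a$, drop it from the notation, and put $\tilde u=u|T$. For $z$ near $e$, the function $\eta(\zeta)=\tilde u(e^{\zeta X}z)$ solves $\Theta(-i\partial_\zeta)\eta=0$ in a fixed disc $|\zeta|<\rho$. For $n\in Z$,
\[
\Theta_n(-i\partial_\zeta)\eta=\tilde u_n(z)e^{in\zeta},\qquad\tilde u_n=\tilde u|\Theta_n(-iX).
\]
By \eqref{interp} the left side is $O(e^{\eps|n|})$ for $|\zeta|\le\rho/2$. So $|\tilde u_n|\le Me^{-\rho|n|/3}$, uniformly near $e$.

The $e^{in\zeta}$, $n\in Z$, span a dense subspace of the solutions in the disc. This is classical \cite{Va}: the Laplace transform of a functional annihilating them is divisible by $\Theta$, and the quotient has the same exponential type. Since the expansion depends continuously on $\eta$, we get
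\[
\tilde u(e^{\zeta X}z)=\sum_{n\in Z}\tilde u_n(z)e^{in\zeta}.
\]
The right side is holomorphic for $|\operatorname{Im}\zeta|<\rho/3$ and has period $2\pi$. So $\tilde u$ continues analytically around the loop $e^{tX}$ and returns to itself. The same holds for $u=\tilde u|Q$, because $Q$ is a local operator. The continuation still solves the system.

By right invariance, every germ at any $x\in G$ continues along each path $e^{tX_a}x$. Let $X_1,\dots,X_d$ be a basis of $\g$. Continuing successively along these directions, every germ at $x$ extends to the neighborhood $\{e^{t_1X_1}\cdots e^{t_dX_d}x:|t_a|<\eps\}$, where $\eps$ depends only on the basis. So $\Sc$ is locally constant. Its monodromy is trivial on a set of generators of $\pi_1(G)$. \qed

\paragraph{Admissibility.}
Consider the solutions on which the Casimir element of $K$, acting by right translations, has a given eigenvalue. They are also killed by a fixed polynomial in the Casimir element of $G$. So they satisfy a fixed elliptic equation with analytic coefficients.

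Since they are defined on all of $G$, they all extend to bounded holomorphic functions on one ball $B_\rho$. They form a closed subspace for both of the norms $\|\cdot\|_\rho$ and $\|\cdot\|_{\rho/2}$, and the restriction map is compact. So this space is finite-dimensional.

Hence the $K$-finite elements of $\Sc(G)$ form an admissible $(\g,K)$-module killed by $J$. By Harish-Chandra's theorem \cite[\S4.2]{Wa2}, it has finite length.

\paragraph{End of the proof.}
Among finite subsets of $I$ containing \eqref{equations}, choose $\{P_1,\dots,P_q\}$ for which this length is least. Adding another element of $I$ does not change the module, so $I$ kills all $K$-finite solutions. The Fourier series along $K$ of an analytic function on $G$ converges in a complex neighborhood of $e$. So $I$ kills all solutions.

By Theorem \ref{generation}, the germs $\phi_v$ form a closed subspace of $\Oc_e$, and its annihilator is $I$. By Hahn--Banach, every solution is therefore some $\phi_v$. Conversely, each $\phi_v$ is a solution. With Proposition \ref{constant} this proves (a).

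The orthogonal of $\sum P_a\Uo$ in $\Oc_e$ is the space of solution germs, which is $I^\perp$. So the closure of this ideal is $I$. The annihilator of $\ell|g$ is $\Ad(g^{-1})I$. Hence $\ell|g\in\CC\ell$ implies $\Ad(g)I=I$, and this applies to $g\in\Gamma$. Conversely, if $\Ad(g)I=I$, then $u\mapsto u|g$ preserves the solutions and commutes with right translations. It defines an endomorphism of $\pi$, which is a scalar if $\operatorname{End}(\pi)=\CC$. This proves (b). \qed

\subsection{Holomorphic forms}

\paragraph{Proof of Theorem \ref{holomorphic}.}
(a) Lift $f$ to a $K$-equivariant function on $G$ with values in an irreducible $K$-module $L$. Its components generate a highest weight module $\pi$. The $K$-type $L^*$ which they span occurs in $\pi$ once, so $\operatorname{End}(\pi)=\CC$. Take the $P_a$ from Theorem \ref{system}.

A solution on a connected open subset of $G/K$ lifts to a connected open subset of $G$. Its components have the form $\phi_v$, so they define a $K$-map $L^*\to E$. By Schur's lemma this map is proportional to the one defined by $f$.

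(b) Let $G$ be the metaplectic group. For $k>\frac{n-1}2$ the generalized Verma module $\mathbf V_k$ of scalar weight $k$ is irreducible \cite{Wa1}. So the $f_a$ generate a module $\pi\simeq\mathbf V_k^{\oplus m}$. By Theorem \ref{schmid},
\[
V=\operatorname{Hom}_{\g,K}(\mathbf V_k,C^\infty(G))^{\oplus m}=\Oc(\Hen_n)^{\oplus m},
\]
with the slash action of weight $k$, and $\ell=(f_1,\dots,f_m)$. Now apply Theorem \ref{generation}. \qed

\paragraph{The characteristic variety.}
Let $f$ have scalar weight, and let $\mathcal M$ be the $\mathcal D^\infty$-module on $G/K$ defined by its system. Let $\mathcal E^\RR$ be the sheaf of holomorphic microlocal operators.

\begin{prop}\label{char}
The module $\mathcal E^\RR\otimes_{\mathcal D^\infty}\mathcal M$ vanishes outside the zero section.
\end{prop}

\pf Let $(z,\eta)$ be a nonzero holomorphic covector. The vector fields $X_a$ span the real tangent space at $z$, so $\eta(X_a)\notin i\RR$ for some $a$. Choose coordinates and a trivialization in which $X_a$ acts as $\partial/\partial z_1$. The total symbol $\Theta^a(-i\lambda_1)$ has no zeros in a conic neighborhood of $\eta$. By \cite[Th.~1]{AKK}, this implies that $\Theta^a(-iX_a)$ is invertible in $\mathcal E^\RR$ at $(z,\eta)$. If $u$ is the generator of $\mathcal M$, then \eqref{equations} gives there first $u|T_a=0$ and then $u=0$. \qed

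\appendix
\numberwithin{equation}{section}
\section{Orbits of the centralizer: proof of Proposition \ref{dynamics}}

\paragraph{Results on unipotent flows.}
We use the following three facts, valid for any connected unipotent subgroup $U\subset G$.

\begin{enumerate}
\item[(D1)] (\cite{DM1}, \cite[Th.~2.2]{Sh}.) There are finitely many nonzero vectors $p_a$ in finite-dimensional representations of $G$, with closed discrete $\Gamma$-orbits, which have the following property. For every $\eps>0$ there is a compact subset of $\Gamma\backslash G$ meeting every orbit $\Gamma gU$, unless some $g^{-1}\gamma p_a$, $\gamma\in\Gamma$, is fixed by $U$ and has norm less than $\eps$.

\item[(D2)] (\cite{Ra}, see also \cite{MS}.) The closure of a $U$-orbit is the support of a homogeneous probability measure, which is ergodic for a one-parameter subgroup of $U$.

\item[(D3)] (\cite{MS}, \cite[Th.~3.4]{DM2}.) Let $\mu_j$ be such measures whose supports meet a fixed compact set. A subsequence converges to the invariant probability measure on a closed orbit $\Gamma g_0H$ of a connected group $H$. Along it, $\operatorname{supp}\mu_j\subset\Gamma g_0Hg_j$ with $g_j\to e$. If $p_H$ spans $\bigwedge^{\dim H}\operatorname{Lie}(H)\subset\bigwedge^{\dim H}\g$, then $H$ fixes $p_H$, and $\Gamma g_0p_H$ is closed and discrete.
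\end{enumerate}

\paragraph{Contraction of fixed vectors.}
Let $G_1$ be the product of the simple factors in which $\xi$ has a nonzero component. Write a finite-dimensional representation as $R=R^{G_1}\oplus R'$, with $R'$ stable under $G$.

The $U$-fixed subspace of $R'$ is stable under $h_\xi$ and killed by $\xi$, so its weights are nonnegative. A vector of weight zero in it is killed by the $\mathfrak{sl}_2$-triple and by $\operatorname{Lie}(U)$. Together these generate a subalgebra containing all nontrivial $\mathfrak{sl}_2$-isotypic components of $\g$. Those components generate an ideal, which contains $\xi$. So the vector is $G_1$-fixed, and hence zero.

Thus the $U$-fixed vectors of $R'$ lie in the sum of the positive weight spaces of $h_\xi$. This sum is $\mathbf P_\xi$-stable, so it is the same for $h'$. Therefore
\begin{equation}\label{contract}
e^{-th'}\to0\ \text{ on }(R')^U\text{ as }t\to+\infty,\qquad e^{-th'}=1\ \text{ on }R^{G_1}.
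\end{equation}

\paragraph{The proof.}
Suppose that $x_j\in C$, $t_j\to\infty$, and that the orbits $\Gamma x_je^{-t_jh'}U$ all miss $\Gamma B$. Their closures miss it too. Let $\mu_j$ be the measures given by (D2).

If $w=(x_je^{-t_jh'})^{-1}\gamma p_a$ is $U$-fixed, then $\|\gamma p_a\|\le M\|w\|$ by \eqref{contract}, with $M$ independent of $j$. As $\|\gamma p_a\|$ is bounded below, so is $\|w\|$. By (D1), all the orbits meet a fixed compact set. So (D3) applies, and the limit orbit $\Gamma g_0H$ misses $\Gamma B$.

Write $x_je^{-t_jh'}=\gamma_jg_0h_jg_j$ with $\gamma_j\in\Gamma$, $h_j\in H$. The inclusion of supports gives $g_jUg_j^{-1}\subset H$. So the vectors $g_j^{-1}p_H$ are $U$-fixed, and they are bounded. We have
\[
\gamma_jg_0p_H=x_je^{-t_jh'}\,g_j^{-1}p_H .
\]
By \eqref{contract}, the right side is bounded and its $R'$-component tends to zero. The left side lies in a closed discrete set, so it is constant along a subsequence and belongs to $R^{G_1}$.

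Hence $G_1$ fixes $p_H$ and normalizes $H$. As $H$ contains a conjugate of $U$, it contains $G_1$. By irreducibility of $\Gamma$, the closed set $\Gamma g_0H\supset\Gamma G_1g_0$ is all of $G$. This contradicts the fact that it misses $\Gamma B$. \qed

\begin{thebibliography}{GKKS}\small
\bibitem[AKK]{AKK} T. Aoki, M. Kashiwara, T. Kawai. On a class of linear differential operators of infinite order with finite index. Adv. Math. 62 (1986).
\bibitem[BR]{BR} J. Bernstein, A. Reznikov. Sobolev norms of automorphic functionals. IMRN 2002, 2155--2174.
\bibitem[Bo]{Bo} A. Borel. Introduction aux groupes arithm\'etiques. Hermann, 1969.
\bibitem[CO]{CO} W. Casselman, M. S. Osborne. The restriction of admissible representations to $\n$. Math. Ann. 233 (1978).
\bibitem[DM1]{DM1} S. G. Dani, G. A. Margulis. Asymptotic behaviour of trajectories of unipotent flows on homogeneous spaces. Proc. Indian Acad. Sci. 101 (1991).
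\bibitem[DM2]{DM2} S. G. Dani, G. A. Margulis. Limit distributions of orbits of unipotent flows and values of quadratic forms. Adv. Soviet Math. 16 (1993).
\bibitem[GR]{GR} H. Garland, M. S. Raghunathan. Fundamental domains for lattices in $\RR$-rank 1 semisimple Lie groups. Ann. Math. 92 (1970).
\bibitem[GKKS]{GKKS} H. Gimperlein, B. Kr\"otz, J. Kuit, H. Schlichtkrull. A Paley--Wiener theorem for Harish-Chandra modules. arXiv:2010.04464.
\bibitem[GKS]{GKS} H. Gimperlein, B. Kr\"otz, H. Schlichtkrull. Analytic representation theory of Lie groups. arXiv:1002.4345.
\bibitem[GW]{GW} R. Goodman, N. Wallach. Whittaker vectors and conical vectors. J. Funct. Anal. 39 (1980).
\bibitem[HT]{HT} N. Hanges, F. Treves. Propagation of holomorphic extendability of CR functions. Math. Ann. 263 (1983).
\bibitem[H\"o]{Ho} L. H\"ormander. The analysis of linear partial differential operators I. Springer, 1983.
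\bibitem[Ka]{Ka} M. Kapranov. Supersymmetry, differential operators of infinite order and theta functions. arXiv:2608.12846.
\bibitem[KKT]{KKT} M. Kashiwara, T. Kawai, Y. Takei. The structure of cohomology groups associated with the theta-zerovalues. In: Geometrical and algebraical aspects in several complex variables, 1991.
\bibitem[KS]{KS} M. Kashiwara, W. Schmid. Quasi-equivariant $\mathcal D$-modules, equivariant derived category, and representations of reductive Lie groups. Progr. Math. 123 (1994).
\bibitem[Kw1]{Kw1} T. Kawai. The Fabry--Ehrenpreis gap theorem and linear differential equations of infinite order. Amer. J. Math. 109 (1987).
\bibitem[Kw2]{Kw2} T. Kawai. On examples of $\RR$-holonomic complexes. RIMS K\^oky\^uroku 854 (1993), 20--21.
\bibitem[KrS]{KrS} B. Kr\"otz, E. Sayag. Automorphic sup norms and rigidity. arXiv:2612.39934.
\bibitem[Mar]{Mar} G. A. Margulis. Discrete subgroups of semisimple Lie groups. Springer, 1991.
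\bibitem[Mat]{Ma} H. Matumoto. Whittaker vectors and the Goodman--Wallach operators. Acta Math. 161 (1988).
\bibitem[MS]{MS} S. Mozes, N. Shah. On the space of ergodic invariant measures of unipotent flows. Ergodic Theory Dynam. Systems 15 (1995), 149--159.
\bibitem[NV]{NV} P. Nelson, A. Venkatesh. The orbit method and analysis of automorphic forms. Acta Math. 226 (2021).
\bibitem[Ra]{Ra} M. Ratner. Raghunathan's topological conjecture and distributions of unipotent flows. Duke Math. J. 63 (1991), 235--280.
\bibitem[Re]{Re} A. Reznikov. Mass of the Frobenius functional on small balls. arXiv:2408.10793.
\bibitem[Sa]{Sa} M. Sato. Pseudo-differential equations and theta functions. Ast\'erisque 2--3 (1973).
\bibitem[SKK]{SKK} M. Sato, M. Kashiwara, T. Kawai. Linear differential equations of infinite order and theta functions. Adv. Math. 47 (1983).
\bibitem[Sc]{Sc} W. Schmid. Boundary value problems for group invariant differential equations. Ast\'erisque, hors s\'erie (1985).
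\bibitem[Sh]{Sh} N. Shah. Limit distributions of expanding translates of certain orbits on homogeneous spaces. Proc. Indian Acad. Sci. 106 (1996), 105--125.
\bibitem[Va]{Va} G. Valiron. Sur les solutions des \'equations diff\'erentielles lin\'eaires d'ordre infini et \`a coefficients constants. Ann. Sci. \'Ecole Norm. Sup. 46 (1929).
\bibitem[Wa1]{Wa1} N. Wallach. The analytic continuation of the discrete series II. Trans. Amer. Math. Soc. 251 (1979).
\bibitem[Wa2]{Wa2} N. Wallach. Real reductive groups I. Academic Press, 1988.
\bibitem[Yo]{Yo} J. Yoshida. On the geometry of differential equations associated with the theta-zerovalue. Publ. RIMS 31 (1995), 847--872.
\end{thebibliography}
\end{document}
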